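\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\bA{{\mathbb A}}\def\CC{{\mathbb C}}\def\KK{{\mathbb K}}
\def\PP{{\mathbb P}}\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}
\def\bS{{\mathbb S}}\def\ZZ{{\mathbb Z}}\def\Gm{{\mathbb G}_m}
\def\C{{\mathcal C}}\def\E{{\mathcal E}}\def\F{{\mathcal F}}
\def\K{{\mathcal K}}\def\O{{\mathcal O}}\def\P{{\mathcal P}}
\def\Q{{\mathcal Q}}\def\ee{{\mathbf e}}\def\bE{{\mathbf E}}
\def\mir{{\bf mir}}\def\Re{{\rm Re}\,}\def\Zh{\widehat{\ZZ}}
\def\wt{\widetilde}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\holim}{holim}

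\begin{document}
\title[Arithmetic Gamma integral structure]{Arithmetic Gamma integral structure for invertible polynomials and toric mirror pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Otani and Takahashi identified the Milnor lattice of the transpose of a chain type polynomial with a lattice of matrix factorizations, so that periods are given by the Gamma class. We prove that this identification also computes the action of the absolute Galois group of $\QQ$. The action becomes an Adams operation multiplied by a Gamma class formed with Anderson's hyperadelic Gamma function. The result holds on the whole of topological $K$-theory, torsion included, for all invertible polynomials with arbitrary groups of diagonal symmetries, and more generally for all graded toric Landau--Ginzburg mirror pairs.
\end{abstract}
\maketitle

\section{Introduction}

Let $\wt f$ be a weighted homogeneous polynomial in $n$ variables with rational coefficients and an isolated critical point, and put $V=\wt f^{-1}(1)$. The Milnor lattice $H_n(\CC^n,V;\ZZ)$ carries two structures of arithmetic origin. It is paired with polynomial $n$-forms through exponential periods. Its profinite completion is an \'etale homology group, on which $G_\QQ={\rm Gal}(\overline\QQ/\QQ)$ acts. Mirror symmetry is known to describe the first structure in many cases. We show that it describes the second.

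Periods are described by the {\em Gamma integral structure} of Iritani \cite{I1} and Katzarkov--Kontsevich--Pantev \cite{KKP}. This is the image of a $K$-group under the Chern character multiplied by the Gamma class. Iritani matched it with a lattice of cycles on the mirror for weak Fano toric orbifolds \cite{I1} and for the ambient part of toric Calabi--Yau hypersurfaces \cite{I2}. See \cite{AGIS,Y} for a tropical approach and \cite{CIR} for Landau--Ginzburg orbifolds.

An invertible polynomial and its {\em Berglund--H\"ubsch transpose} \cite{BH} have the form
\begin{equation}\label{eq:BH}
f=\sum_{j=1}^n\prod_{i=1}^n z_i^{E_{ji}},\qquad \wt f=\sum_{i=1}^n\prod_{j=1}^n x_j^{E_{ji}},\qquad \det E\neq0,
\end{equation}
and have isolated critical points. Let $G_f$ be the group of all diagonal symmetries of $f$. For ADE singularities, Milanov--Zha \cite{MZ} identified the Milnor lattice of $\wt f$ with a $G_f$-equivariant topological $K$-group of $f$. For $f$ of chain type, Otani--Takahashi \cite{OT} identified it with the Grothendieck group of maximally graded matrix factorizations of $f$. Their isomorphism respects a cyclic symmetry and expresses the periods by the Gamma class.

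On the Galois side, Weil's method \cite{W} expresses the Frobenius eigenvalues of such hypersurfaces by Jacobi sums. Zeta functions of Berglund--H\"ubsch mirrors are studied in \cite{DKSSVW,AP}, and limit motives of mirror families in \cite{KY}. Eigenvalues do not determine an integral representation. For Fermat curves, the integral representation was determined by Ihara \cite{Ih} and Anderson \cite{A1,A2}. It is given by an adelic analogue of the Beta function, which Anderson factored by means of a {\em hyperadelic Gamma function} $\Gamma_g$, $g\in G_\QQ$.

Let $\chi:G_\QQ\to\Zh^\times$ be the cyclotomic character, $\psi^k$ the Adams operations, and $L_1,\dots,L_n$ the coordinate characters of $G_f$.

\begin{thm}[Theorem \ref{thm:period}, Corollaries \ref{cor:Milnor} and \ref{cor:chain}]\label{thm:intro1}
For every invertible polynomial $f$ there is an isomorphism
\[
\mir:H_n(\CC^n,V;\ZZ)\longrightarrow K^0_{c,G_f}(\{\Re f\ge0\})
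\]
which takes diagonal symmetries to twists by characters and expresses exponential periods by Euler's Gamma function. For all $g\in G_\QQ$ and $\gamma\in H_n(\CC^n,V;\Zh)$ we have
\[
\mir(g\gamma)=\frac{\Gamma_g(L_1)\cdots\Gamma_g(L_n)}{\Gamma_g(L_1\cdots L_n)}\cdot\psi^{\chi(g)}\,\mir(\gamma).
\]
For $f$ of chain type, the target is the Grothendieck group of matrix factorizations and $\mir$ recovers the isomorphism of \cite{OT}.
\end{thm}

This is a special case of a theorem on toric Landau--Ginzburg models $(X,W)$ and $(\wt X,\wt W)$ which are dual in the sense of Clarke \cite{Cl,HL} and have weighted homogeneous potentials. We call them graded dual pairs. They include the Berglund--H\"ubsch--Henningson pairs \cite{BHe} for all groups, with or without isolated critical points, and the models of Batyrev--Borisov Calabi--Yau complete intersections \cite{BB}. When $\wt W$ has moduli, the Galois action is taken at a tangential base point at the large complex structure limit.

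\begin{thm}[Theorems \ref{thm:lattice} and \ref{thm:Galois}]\label{thm:intro2}
For every graded dual pair of dimension $n$ there is an isomorphism $\mir:K_{n-*}(\wt X,\wt W)\to K_c^*(X,W)$ such that, after tensoring with $\Zh$,
\[
\mir\circ\bigl(\psi^{\chi(g)}g\bigr)=\widehat\Gamma_g\,\psi^{\chi(g)}\circ\mir,\qquad g\in G_\QQ.
\]
Here $\widehat\Gamma_g=\prod_i\Gamma_g(L_i)/\Gamma_g(\prod_iL_i)$, and the $L_i$ are the line bundles of the toric divisors of $X$.
\end{thm}

On the left, $g$ acts through the \'etale homotopy type. The factor $\psi^{\chi(g)}$ there accounts for the Galois action on the coefficients of \'etale $K$-theory, and it is the identity on a Milnor lattice. The theorem applies to all classes, including torsion classes, classes of twisted sectors and non-ambient classes. We do not compare the Euler and Seifert forms, and we compute periods only in the case \eqref{eq:BH}.

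The isomorphism $\mir$ is a form of $T$-duality in $K$-theory \cite{Ho}. Its construction uses the idea of tropical localization \cite{Ab} and skeleta of the kind introduced in \cite{FLTZ,RSTZ}, which Gammage \cite{Ga} applied to Berglund--H\"ubsch Milnor fibers. The link between Frobenius maps and Adams operations is due to Quillen \cite{Q} and Sullivan \cite{Su}; see also \cite{Bo} on Frobenius lifts. The main additional step is Proposition \ref{prop:Beta}. It says that Anderson's Beta function is the universal discrepancy between the Galois actions on cohomology relative to $\{\sum y_i=1\}$ and relative to $\bigcup\{y_i=1\}$.

Section \ref{sec:prelim} defines the pairs, their $K$-groups and the Galois action, and Section \ref{sec:main} states the results. We construct $\mir$ in Section \ref{sec:lattice}, prove its Galois equivariance in Section \ref{sec:Galois}, and compute periods in Section \ref{sec:period}.

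\section{Preliminaries}\label{sec:prelim}

We write $\ee[\alpha]=e^{2\pi\sqrt{-1}\alpha}$ and $[m]=\{1,\dots,m\}$, and we take $\overline\QQ\subset\CC$.

\subsection{Graded dual pairs}
Let $N$ and $M$ be dual lattices of rank $n$.

\begin{defn}
A {\em graded dual pair} consists of the following data.
\begin{itemize}
\item Distinct vectors $v_1,\dots,v_m\in N$ and distinct vectors $w_1,\dots,w_l\in M$, with $m,l\ge1$ and $\langle w_j,v_i\rangle\ge0$. Each of the two families lies in an affine hyperplane which misses the origin.
\item Regular triangulations $\Sigma$ and $\wt\Sigma$ of their convex hulls, whose vertices are exactly these vectors.
\end{itemize}
\end{defn}

We regard $\Sigma$ both as a fan and as a set of subsets of $[m]$ containing $\emptyset$. By regularity we can fix $h\in\ZZ^m$ such that the function which is linear on each cone and equals $h_i$ at $v_i$ is strictly convex. Fix $h'\in\ZZ^l$ for $\wt\Sigma$ in the same way.

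Let $X$ be the toric orbifold glued from the charts
\[
X_\sigma=\bigl[\bigl((N\otimes\Gm)\times\bA^\sigma\bigr)/\Gm^\sigma\bigr],\qquad t\cdot(\theta,z)=(v(t)^{-1}\theta,\,tz),\qquad \sigma\in\Sigma,
\]
where $v(t)=\prod_{i\in\sigma}v_i\otimes t_i$. Let $L_i$ be the line bundle of the divisor $\{z_i=0\}$. On $X_\sigma$ it is given by the character $t_i$ if $i\in\sigma$, and it is trivial otherwise. The character $w_j$ extends to the regular function $z^{w_j}:=\theta^{w_j}\prod_i z_i^{\langle w_j,v_i\rangle}$. Define $\wt X$, its charts $\wt X_\tau$ and the functions $x^{v_i}$ symmetrically. Put
\[
W=\sum_{j=1}^l q^{h'_j}z^{w_j},\qquad \wt W=\sum_{i=1}^m q^{h_i}x^{v_i},\qquad V=\{\wt W=1\}\subset\wt X.
\]
In topological statements, $q$ is a sufficiently small positive number.

\begin{ex}\label{ex:BH}
Let $E$ be any matrix of non-negative integers with $\det E\ne0$. Define $f$ and $\wt f$ by \eqref{eq:BH}, and let $G\subset G_f$ be a subgroup. Take $N=\{c\in\QQ^n\mid(\ee[c_1],\dots,\ee[c_n])\in G\}$, the standard basis vectors $v_i$, and the rows $w_j$ of $E$. Both triangulations are simplices, and we take $h=h'=0$. Then $(X,W)=([\CC^n/G],f)$ and $(\wt X,\wt W)=([\CC^n/\wt G],\wt f)$, where $\wt G$ is the dual group of \cite{BHe}. For $G=G_f$ the group $\wt G$ is trivial.
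\end{ex}

\begin{ex}\label{ex:BB}
Dual nef-partitions give dual reflexive Gorenstein cones \cite{BB}. Projective crepant simplicial subdivisions of the two ambient fans then give a graded dual pair. Here $X$ is the total space of a bundle $\E^\vee$ over a projective toric orbifold $\PP$. The function $W$ is linear on the fibers and corresponds to a section of $\E$, whose zero locus is the Calabi--Yau complete intersection $Y$. In the same way $(\wt X,\wt W)$ defines the mirror $\wt Y\subset\wt\PP$.
\end{ex}

\subsection{$K$-groups}
All our stacks have finite abelian stabilizers. Let $K(Y)$ be the topological $K$-theory spectrum of such a stack, defined by orbifold vector bundles. For a stack, or a pair, of finite homotopy type, put
\[
K^i(Y)=\pi_{-i}K(Y),\qquad K(Y)^\vee={\rm Hom}_{KU}(K(Y),KU),\qquad K_i(Y)=\pi_iK(Y)^\vee.
\]
The subscript $c$ denotes compact supports.

\begin{defn}
Put $K_*(\wt X,\wt W)=K_*(\wt X,V)$ and $K_c^*(X,W)=K_c^*(\{\Re W\ge0\})$. Let $\epsilon_i$ be the monodromy on $K_*(\wt X,\wt W)$ along the loop which multiplies the coefficient of $x^{v_i}$ by $\ee[-\alpha]$, $0\le\alpha\le1$.
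\end{defn}

Suppose that $f$ in Example \ref{ex:BH} has an isolated critical point. For an equivariant matrix factorization with differential $d$, the operator $(d+d^*)^2=2\Re f+dd^*+d^*d$ is positive on $\{\Re f\ge0\}\setminus\{0\}$. So $d+d^*$ defines a class in $K^0_c(X,W)$ (cf.\ \cite{Br}).

We also need other cohomology theories. Let $\bE$ be a contravariant functor to spectra from the $2$-category of groupoids $BG$, with $G$ finite abelian, and faithful functors. Let $Y^{(G)}$ be the stack of representable maps $BG\to Y$. The homotopy end
\begin{equation}\label{eq:end}
\bE(Y)=\int_{BG}\Gamma\bigl(Y^{(G)},\bE(BG)\bigr)
\end{equation}
is the cohomology theory with the given values on the $BG$ \cite{GH}. Here $\Gamma$ denotes derived sections, in this case of a constant sheaf. The functor $BG\mapsto K(BG)$ gives $K(Y)$. On the coarse space of $Y$, the theory $\bE$ defines a sheaf of spectra $\K$. Its stalk at a point with stabilizer $G$ is $\bE(BG)$. In particular, the formation of $\K$ commutes with restriction to closed substacks.

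Let $p$ be a prime which divides the order of no stabilizer. The Adams operation $\psi^p$ is a natural automorphism of the commutative ring spectrum $K(Y)[1/p]$, and $\psi^pL=L^p$ for line bundles $L$ (see \cite{Lu} for equivariant $K$-theory in this functorial form). It acts on $K_*(Y)[1/p]$ by conjugation, and so it fixes the fundamental class in $\wt K_n(S^n)$. By continuity one obtains operations $\psi^k$, $k\in\Zh^\times$, on the $K$-groups tensored with $\Zh$.

\subsection{The Galois action}
Call $\bE$ {\em finite} if the groups $\pi_i\bE(BG)$ are finite and vanish for large $|i|$. Call a sheaf of spectra {\em constructible} if it has finitely many non-zero homotopy sheaves, each constructible with finite stalks. The finiteness, base change and comparison theorems for \'etale direct images and nearby cycles \cite{SGA} extend to such sheaves by induction on the Postnikov tower. So for finite $\bE$ we may read \eqref{eq:end} in the \'etale topology. Then $\K$ is a constructible \'etale sheaf, and it is Galois equivariant if $Y$ is defined over $\QQ$.

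The pair $(\wt X,V)$ is defined over $\QQ[q^{\pm1}]$. The group $G_\QQ$ acts through the coefficients on the algebraically closed field $\KK=\bigcup_e\overline\QQ((q^{1/e}))$, and hence on $\bE(\wt X_\KK,V_\KK)$. The positive real roots of $q$ identify this spectrum with $\bE(\wt X,V)$ for small $q>0$. This is Deligne's tangential base point \cite[\S15]{De}. If $h=0$, we get the usual Galois action.

Postnikov truncations of $BG\mapsto K(BG)/b$ are finite, and they compute $K^i(-;\ZZ/b)$ in any given range of degrees. We obtain a continuous action on $K^*(\wt X,V;\QQ/\ZZ)$. It induces an action on the Pontryagin dual group, which is $K_*(\wt X,\wt W)\otimes\Zh$. For varieties, this is the Galois symmetry of \cite{Su}.

\subsection{The adelic Beta function}
For $e\ge1$ put $F_e=\{\sum u_i^e=1\}$ and $\partial=\{\prod u_i=0\}$ in $\bA^m$. Let $\epsilon_i$ multiply $u_i$ by $\ee[1/e]$. The group
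\[
H_m(\bA^m,F_e\cup\partial;\ZZ)\cong H_{m-1}(F_e,F_e\cap\partial;\ZZ)
\]
is free of rank one over $\ZZ[\mu_e^m]$. A generator is the simplex $\Delta=\{u_i\ge0,\ \sum u_i^e\le1\}$. This classical fact also follows from Lemma \ref{lem:monodromic} below. The equations
\begin{equation}\label{eq:Beta}
g\Delta=B_g(\epsilon_1,\dots,\epsilon_m)\,\Delta
\end{equation}
in \'etale homology are compatible as $e$ varies. They define a unit $B_g\in\Zh[[\Zh^m]]$.

For $m=2$ this is Anderson's adelic Beta function. After an extension of the coefficient ring, it has the form $\Gamma_g(\epsilon_1)\Gamma_g(\epsilon_2)/\Gamma_g(\epsilon_1\epsilon_2)$ \cite{A1,A2}. The map of Fermat hypersurfaces $(u,(s,t))\mapsto(su,t)$ takes the product of the real simplices to the real simplex. Hence
\[
B_g(\epsilon_1,\dots,\epsilon_m)=B_g(\epsilon_1,\dots,\epsilon_{m-1})\,B_g(\epsilon_1\cdots\epsilon_{m-1},\epsilon_m)=\frac{\prod_i\Gamma_g(\epsilon_i)}{\Gamma_g(\prod_i\epsilon_i)}.
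\]
Our proofs use only \eqref{eq:Beta}.

\section{Main results}\label{sec:main}

Fix a graded dual pair.

\begin{thm}\label{thm:lattice}
There is an isomorphism of finitely generated groups
\[
\mir:K_{n-*}(\wt X,\wt W)\longrightarrow K_c^*(X,W)
\]
such that $\mir(\epsilon_i\gamma)=L_i\cdot\mir(\gamma)$ for all $i$.
\end{thm}

From now on $\mir$ is the isomorphism constructed in Section \ref{sec:lattice}.

\begin{defn}
For $g\in G_\QQ$, the {\em arithmetic Gamma class} is the operator $\widehat\Gamma_g=B_g(L_1,\dots,L_m)$ on $K_c^*(X,W)\otimes\Zh$.
\end{defn}

It is well defined because each $L_i$ acts with finite order on $K_c^*(X,W)/b$ for every $b\ge1$.

\begin{thm}\label{thm:Galois}
For all $g\in G_\QQ$ and $\gamma\in K_*(\wt X,\wt W)\otimes\Zh$ we have
\[
\mir\bigl(\psi^{\chi(g)}g\gamma\bigr)=\widehat\Gamma_g\cdot\psi^{\chi(g)}\mir(\gamma).
\]
\end{thm}

\begin{rem}
In Example \ref{ex:BB}, the set $\{\Re W\ge0\}$ is a bundle of closed half-spaces over $\PP\setminus Y$. Hence $K^*_c(X,W)=K^*_c(\E^\vee|_Y)$. The hypersurface $V$ is an affine bundle over $\wt\PP\setminus\wt Y$, so $K_*(\wt X,\wt W)=K_*(\wt\PP,\wt\PP\setminus\wt Y)$. By the Thom isomorphism, the two groups in Theorem \ref{thm:Galois} are the completions of the full groups $K_*(\wt Y)$ and $K^*(Y)$.
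\end{rem}

Next we take Example \ref{ex:BH} with $G=G_f$, and order the monomials so that $\det E>0$. For ${\bf k}\in\ZZ_{\ge0}^n$ define $c\in\QQ^n$ by $\sum_iE_{ji}c_i=k_j+1$. Then $\ee[c]=(\ee[c_1],\dots,\ee[c_n])$ lies in $G_f$. Put
\[
\rho=\{i\mid c_i\notin\ZZ_{\le0}\},\qquad Z=\{z\in\CC^n\mid z_i=0\text{ for }i\in\rho\}.
\]
For each $j$ there is an $i$ with $E_{ji}c_i>0$. So every monomial of $f$ vanishes on $Z$. The restriction to $Z$ of a class $\beta\in K_c^0(X,W)$ is ${\rm ind}_Z(\beta)\cdot[\O_0]$, where $[\O_0]$ is the Koszul class of the origin in $Z$ and ${\rm ind}_Z(\beta)$ is a virtual character of $G_f$.

\begin{thm}\label{thm:period}
Let $\gamma\in K_n(\CC^n,V)$, and regard its Chern character in $H_n(\CC^n,V;\QQ)$ as a rapid decay cycle. For a suitable choice of the overall sign of $\mir$,
\[
\int_\gamma e^{-\wt f}\,{\bf x}^{\bf k}d{\bf x}=\frac1{|G_f|}\prod_{i\in\rho}\Gamma(c_i)\prod_{i\notin\rho}\frac{2\pi\sqrt{-1}\,(-1)^{c_i}}{(-c_i)!}\cdot{\rm ind}_Z(\mir\,\gamma)(\ee[c]).
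\]
\end{thm}

\begin{cor}\label{cor:Milnor}
For an invertible polynomial $f$, the map $\mir$ identifies $H_n(\CC^n,V;\ZZ)$ with $K^0_{c,G_f}(\{\Re f\ge0\})$. It identifies the action of $g$ on \'etale homology with $\widehat\Gamma_g\psi^{\chi(g)}$.
\end{cor}

\begin{proof}
By Milnor's theorem, the cone of $V\to\CC^n$ is a bouquet of $n$-spheres. So the Atiyah--Hirzebruch spectral sequence identifies $K_n$ with $H_n$, compatibly with the Galois action, and $\psi^k$ is the identity on $K_n$.
\end{proof}

Finally let $f=z_1^{a_1}z_2+\dots+z_{n-1}^{a_{n-1}}z_n+z_n^{a_n}$, $a_i\ge2$, and $I=\{i\in[n]\mid i\equiv n\bmod2\}$. The exceptional collection used in \cite{OT} consists of the stabilization $E_1$ of $\CC[z]/(z_i\mid i\in I)$ and its twists $E_j=L_1^{(-1)^n(j-1)}E_1$. Here $j$ runs from $1$ to the Milnor number of $\wt f$.

\begin{cor}\label{cor:chain}
The cycles $\gamma_j=\mir^{-1}[E_j]$ have the periods prescribed in \cite[Section 5]{OT}, up to the signs of the basis forms. They are a basis of the Milnor lattice. The Galois action is determined by $g\epsilon_i=\epsilon_i^{\chi(g)}g$ and
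\[
g\gamma_1=B_g(\epsilon_1,\dots,\epsilon_n)\prod_{i\in I}\frac{1-\epsilon_i^{-\chi(g)}}{1-\epsilon_i^{-1}}\cdot\gamma_1,
\]
where the quotients are taken in $\Zh[[\Zh^n]]$.
\end{cor}

\begin{proof}
Write $f=\sum_{i\in I}z_is_i$ with $s_i=z_{i-1}^{a_{i-1}}+z_i^{a_i-1}z_{i+1}$. The first term is omitted for $i=1$, and $z_{n+1}=1$. For the Koszul factorization $E_1$, the operator $d+d^*$ is Clifford multiplication by the section $(z_i+\overline s_i)_{i\in I}$ of $\bigoplus_{i\in I}L_i$. So $[E_1]$ is a pull-back of the Thom class of this bundle, and
\[
\psi^k[E_1]=\prod_{i\in I}\frac{1-L_i^{-k}}{1-L_i^{-1}}\cdot[E_1].
\]
Corollary \ref{cor:Milnor} now gives the Galois action.

For each monomial in the basis of \cite{OT} there is an $n'\equiv n\bmod 2$ with the following property. We have $0<c_i<1$ for $i\le n'$, and $(c_{i-1},c_i)=(0,1)$ for $i\in I$, $i>n'$. On $Z$ the $i$-th component of the section is $0$ for $i\le n'$. For $i>n'$ it is $\overline z_{i-1}^{\,a_{i-1}}$, which has degree $-a_{i-1}$. By Theorem \ref{thm:period}, the period of $\gamma_1$ is
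\[
\prod_{i\le n'}\frac{\Gamma(c_i)}{a_i}\prod_{i\in I,\ i\le n'}(1-\ee[-c_i])\prod_{i\in I,\ i>n'}\frac{-2\pi\sqrt{-1}}{a_i}.
\]
For $\gamma_j$ it is multiplied by $\ee[(-1)^n(j-1)c_1]$. These are the values in \cite{OT}, up to the stated signs. By the main theorem of \cite{OT}, the determinant of this period matrix is, up to sign, that of a basis of the Milnor lattice. So the $\gamma_j$ are a basis.
\end{proof}

In this case $\epsilon_1$ is the generator of the cyclic action in \cite{OT}, and $L_1$ is the grading shift by the degree of $z_1$.

\section{Proof of Theorem \ref{thm:lattice}}\label{sec:lattice}

We express both sides as homotopy colimits of the $K$-theories of dual tori, and then apply a Fourier transform.

Put $y_i=q^{h_i}x^{v_i}$, $\|y\|=\sum|y_i|$ and $\mu=\max(1,|y_1|,\dots,|y_m|)$. Given $0<\delta<1$, call an index $i$ {\em dominant} at a point of $\wt X$ if $|y_i|\ge\delta\mu$. Put $\nu_i=\overline y_i/\max(|y_i|,\delta\mu)$. We always choose $\delta$ small first, and then $q$.

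\begin{lem}\label{lem:fields}
For small $q$ the following hold, whatever phases are given to the coefficients of the $y_i$.
\begin{enumerate}
\item At each point the dominant indices form a simplex of $\Sigma$.
\item Let $\lambda_i$ be locally Lipschitz functions with $|\lambda_i|\le3$. There is a complete vector field, tangent to the torus orbits, along which $\dot y_i=\lambda_iy_i$ for dominant $i$ and $\dot y_i=O(|y_i|)$ for all $i$. In particular $\dot y_i=\lambda_iy_i+O(\delta\mu)$. The implied constants do not depend on $\delta$ or $q$.
\item For $\sigma\in\Sigma$ there is a point of the open torus with $|y_i|=1$ for $i\in\sigma$ and $|y_i|<\delta$ for $i\notin\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S\subset[m]$ be a set which is not in $\Sigma$. Write $\sum_{i\in S}v_i=\sum_{k\in\sigma}b_kv_k$ with $\sigma\in\Sigma$ and $b_k\ge0$. Then $\sum b_k=|S|$. By strict convexity, $\eta=\sum_{i\in S}h_i-\sum b_kh_k$ is positive. Hence
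\begin{equation}\label{eq:SR}
\prod_{i\in S}|y_i|=q^\eta\prod_{k\in\sigma}|y_k|^{b_k}\le q^\eta\mu^{|S|},
\end{equation}
which proves (1).

By (1), the open sets $\{|y_k|<\delta\mu\text{ for }k\notin\sigma\}$, $\sigma\in\Sigma$, cover $\wt X$. Let $\varphi_\sigma$ be a subordinate partition of unity. Choose vectors $e_i^\sigma\in M_\QQ$, $i\in\sigma$, dual to the $v_i$, $i\in\sigma$. The function $\sum_\sigma\varphi_\sigma\sum_{i\in\sigma}\lambda_ie_i^\sigma$ is bounded and takes values in the Lie algebra $M_\CC$ of the torus. It defines the field in (2).

For (3), take $x=q^{-u}$, where $\langle u,v_i\rangle\le h_i$ with equality exactly for $i\in\sigma$.
\end{proof}

Call an inclusion of open sets $O\subset O'$ {\em absorbing} for a flow if both sets are forward invariant and every trajectory in $O'$ enters $O$. The time maps are then open embeddings isotopic to the identity. They carry any compact subset of $O'$ into $O$ in finite time. Hence such an inclusion induces isomorphisms on every theory $\bE$ and on $K_c^*$.

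Call a sheaf of spectra on $\CC^m$ {\em monodromic} if its homotopy sheaves are locally constant on each orbit of $(\CC^*)^m$. Put
\[
H=\Bigl\{\sum y_i=1\Bigr\},\quad C_\sigma=\{y_i=1\text{ for }i\in\sigma\},\quad C=\bigcup_iC_{\{i\}},\quad O=\CC^m\setminus\RR_{\le0}^m.
\]

\begin{lem}\label{lem:monodromic}
For a monodromic sheaf $\F$, the restrictions from $\Gamma(O,\F)$ to $\Gamma(H,\F)$ and to $\Gamma(C,\F)$ are equivalences. They define a natural equivalence
\[
\iota^*:\Gamma(\CC^m,H;\F)\longrightarrow\Gamma(\CC^m,C;\F).
\]
It commutes with the monodromies $\epsilon_i$ obtained by rotating $H$ and $C$ counterclockwise in the $i$-th coordinate.
\end{lem}

\begin{proof}
Sections of $\F$ are invariant under homotopies which preserve the orbits. Cover $O$ by the sets $\{y_i\notin\RR_{\le0}\}$. The intersection of those with $i\in\sigma$ retracts in this way onto $C_\sigma$. This proves the claim for $C$.

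The half-space $O_1=\{\Re\sum y_i>0\}$ retracts onto $H$ by scalar multiplication. Along the flow $\dot y_i=|y_i|$, no $\Re y_i$ decreases, and $\Re y_i\to+\infty$ unless $y_i\in\RR_{\le0}$. So $O_1\subset O$ is absorbing for a flow which preserves the orbits. This proves the claim for $H$. The last assertion follows by rotating $O$ together with $H$ and $C$.
\end{proof}

For $\sigma\in\Sigma$ put $A_\sigma=\{x^{v_i}=1\text{ for }i\in\sigma\}\subset\wt X$. Define $\bE(\wt X,A)$ as the fiber of
\[
\bE(\wt X)\longrightarrow\holim_{\emptyset\ne\sigma\in\Sigma}\bE(A_\sigma).
\]
Define $\bE(\wt X,A(q))$ in the same way from $A_\sigma(q)=y^{-1}(C_\sigma)$. The $v_i$, $i\in\sigma$, are linearly independent. So changing $q$ or the phases only translates each $A_\sigma(q)$ by an element of the torus, and these spectra form a local system.

\begin{prop}\label{prop:B}
There is an equivalence $\bE(\wt X,V)\simeq\bE(\wt X,A)$ which is natural in $\bE$ and commutes with the $\epsilon_i$.
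\end{prop}

\begin{proof}
Take the direct image of $\K$ under $(x,q)\mapsto(y,q)\in\CC^m\times\CC^*$. Let $\F$ be its sheaf of nearby cycles at $q=0$, formed along the positive real axis. By \eqref{eq:SR}, $\F$ is supported on the union of the coordinate subspaces $\CC^\sigma$, $\sigma\in\Sigma$. It is equivariant for the torus of $\wt X$. On this union that torus has the same orbits as $(\CC^*)^m$, so $\F$ is monodromic.

Let $D$ be $H$ or one of the $C_\sigma$, $\sigma\in\Sigma$. There is a torus $S$, mapping to the torus of $\wt X$, such that the action map $S\times D\to\bA^m$ is \'etale. For $H$ use a multiple of a vector $\deg\in M_\QQ$ with $\langle\deg,v_i\rangle=1$ for all $i$. For $C_\sigma$ use multiples of the $e_i^\sigma$. After pull-back along the action map, everything is a product with $S$. Thus the direct image and the nearby cycles commute with restriction to $D$, and we have a specialization map
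\[
{\rm sp}:\bE(y^{-1}D)\longrightarrow\Gamma(D,\F).
\]
Its target is computed from the sets $y^{-1}D\cap\{\mu<R\}$ by letting first $q\to0$ and then $R\to\infty$. We show that $y^{-1}D$ is locally trivial in $q$, and that these subsets are equivalent to $y^{-1}D$ for large $R$, uniformly in small $q$. It follows that ${\rm sp}$ is an equivalence.

For $D=H$ we have $y^{-1}D=V$. Let $\xi$ be the field of Lemma \ref{lem:fields} for $\lambda_i=\nu_i$. On $V$ we have $\|y\|\ge\mu$ and $\xi\wt W=\|y\|+O(\delta\mu)$, so $|\xi\wt W|\ge\mu/2$. Bounded complex multiples of $\xi$ therefore compensate any variation of $\log q$ or of the phases. This gives local triviality. The field $\xi/(\xi\wt W)-\deg$ is tangent to $V$, and along it each $\log|y_i|$ has derivative $-1+O(1/\mu)$. So $V\cap\{\mu<R\}\subset V$ is absorbing for large $R$.

For $D=C_\sigma$, local triviality was noted above. Write $\tau\perp\sigma$ if $\langle w_j,v_i\rangle=0$ for all $j\in\tau$ and $i\in\sigma$. The charts $\wt X_\tau$ with $\tau\perp\sigma$ cover $A_\sigma(q)$. In such a chart, with coordinates $(\theta,x)$, forget $\log|\theta|\in M_\RR$. The fibers of this projection on $A_\sigma(q)$ are affine spaces, and $\mu<R$ cuts out open convex subsets. These are non-empty by Lemma \ref{lem:fields}(3). Indeed, setting a coordinate $x_j$, $j\in\tau$, equal to zero fixes the $y_i$ with $i\in\sigma$ and increases no $|y_k|$. So the inclusion is an equivalence on every chart, and hence globally.

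The set $C_\sigma$ misses the support of $\F$ when $\sigma\notin\Sigma$. We obtain equivalences
\begin{equation}\label{eq:chain}
\bE(\wt X,V)\xrightarrow{\rm sp}\Gamma(\CC^m,H;\F)\xrightarrow{\iota^*}\Gamma(\CC^m,C;\F)\xleftarrow{\rm sp}\bE(\wt X,A(q))\simeq\bE(\wt X,A).
\end{equation}
The last one is transport along the real segment from $q$ to $1$. All the arguments are uniform in the phases, so the composite commutes with the $\epsilon_i$.
\end{proof}

Let $P$ be the set of pairs $\kappa=(\sigma,\tau)\in\Sigma\times\wt\Sigma$ with $\tau\perp\sigma$. Order it by declaring $(\sigma,\tau)\le(\sigma',\tau')$ if $\sigma\supset\sigma'$ and $\tau\subset\tau'$. Put $P_+=\{\sigma\ne\emptyset\}$. For a functor $J$ from $P$ to spectra, put
\[
\C(J)={\rm cofib}\Bigl(\hocolim_{P_+}J\longrightarrow\hocolim_PJ\Bigr).
\]
Define
\begin{align*}
T_\kappa&=\bigl[\{\theta\in N\otimes U(1)\mid\theta^{w_j}=1\text{ for }j\in\tau\}\,/\,U(1)^\sigma\bigr],\\
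\wt T_\kappa&=\bigl[\{(u,\alpha)\in(M_\RR/M)\times\RR^m\mid\langle u,v_i\rangle-\alpha_i\in\ZZ\text{ for }i\in\sigma\}\,/\,U(1)^\tau\bigr].
\end{align*}
The groups act by translations, as in the charts. Then $\wt T_\kappa$ is covariant in $\kappa$ and $T_\kappa$ is contravariant. The stack $\wt T_\kappa$ retracts onto $\{\alpha=0\}$. The variable $\alpha$ records the family $\{x^{v_i}=\ee[\alpha_i]\}$, so that $\epsilon_i$ acts by $\alpha_i\mapsto\alpha_i-1$.

The projection $(\theta,x)\mapsto\theta/|\theta|$ is an equivalence $A_\sigma\cap\wt X_\tau\to\wt T_\kappa$, natural in $\kappa$. Hence $A_\sigma\simeq\hocolim_{\tau\perp\sigma}\wt T_{(\sigma,\tau)}$. Taking the colimits first over $\tau$ and then over $\sigma$, we get
\begin{equation}\label{eq:Bcolim}
K(\wt X,A)^\vee\simeq\C\bigl(K(\wt T_\bullet)^\vee\bigr).
\end{equation}

\begin{prop}\label{prop:A}
An orientation of $N_\RR$ determines an equivalence $K_c(X,W)\simeq\C(K(T_\bullet))[-n]$. It is compatible with the $L_i$ and with the Adams operations.
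\end{prop}

\begin{proof}
We apply Lemma \ref{lem:fields} on $X$. In this proof $y_j=-q^{h_j'}z^{w_j}$, so that $\Re\sum y_j=-\Re W$. Assume $8\delta<1/l$, and put
\begin{gather*}
X'=\{|y_j|<8\text{ for all }j\},\qquad U_1=\Bigl\{\Re\sum y_j>2\Bigr\},\\
U_2=X'\cap\{|y_j|>1/l\text{ and }y_j\notin\RR_{<0}\text{ for some }j\},\qquad\Lambda=X'\setminus U_2.
\end{gather*}
Note that $U_1\cap X'\subset U_2$.

First take the field for $\lambda_j=\nu_j-2$, multiplied by $\min(1,\max(0,\|y\|-6))$. At a point with $\Re\sum y_j=2$ which is not fixed, the derivative of $\Re\sum y_j$ is a positive multiple of $\|y\|-4+O(\delta\mu)>0$. So $U_1$ is forward invariant. Where $\mu\ge7$, the largest $\log|y_j|$ have derivative at most $-1$. Hence $X'\subset X$ and $U_1\cap X'\subset U_1$ are absorbing.

Next choose a Lipschitz function $\varphi:\RR\to[0,1]$ which is positive exactly on $(1/l,8)$, and take
\[
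\lambda_j=\varphi(|y_j|)\,\Re\nu_j+\sqrt{-1}\,{\rm Im}\,\nu_j.
\]
On $X'$, each $y_j=r_je^{\sqrt{-1}\vartheta_j}$ with $r_j>8\delta$ satisfies
\[
\dot\vartheta_j=-\sin\vartheta_j,\qquad\dot r_j=\varphi(r_j)\,r_j\cos\vartheta_j.
\]
The circles $r_j=1/l$ and $r_j=8$ are never crossed, so $X'$ and $U_2$ are invariant. The derivative of $\Re\sum y_j$ is
\[
\sum_jr_j\bigl(\sin^2\vartheta_j+\varphi(r_j)\cos^2\vartheta_j\bigr)+O(\delta).
\]
On the closed polydisc of radius $8$, the sum vanishes only if every $y_j$ lies in $[-1/l,1/l]\cup\{\pm8\}$. In that case $\sum y_j\in[-1,1]+8\ZZ$. By compactness the sum has a positive lower bound on $\{\Re\sum y_j=2\}$. So $U_1\cap X'$ is forward invariant for small $\delta$. Along a trajectory in $U_2$, some $y_j$ tends to $8$, and $\liminf\Re y_k\ge-1/l$ for all $k$. Hence $U_1\cap X'\subset U_2$ is absorbing.

By homogeneity, $\{-2\le\Re W<0\}$ is a product with a half-open interval, so its $K_c^*$ vanishes. Restrictions and extensions by zero now give
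\[
K_c(X,W)\simeq K_c(X\setminus U_1)\simeq K_c(X'\setminus U_1)\simeq K_c(\Lambda).
\]

Let $Q$ be the quotient of the coarse space of $X'$ by the compact torus. To a point of $Q$ assign $(\{i\mid z_i=0\},\{j\mid|y_j|>1/l\})\in P$. Let $Q_\kappa$ be the open set where this pair is at least $\kappa$. The map $\Lambda\to Q$ is proper, and its fiber over a point of type $\kappa$ is $T_\kappa$. Over $Q_\kappa$, the projection $(\theta,z)\mapsto\theta/|\theta|$ maps $\Lambda$ to $T_\kappa$, compatibly in $\kappa$. Comparing stalks, we see that the direct image of the $K$-theory sheaf on $Q$ is the pull-back of the functor $K(T_\bullet)$ from $P$.

Pulling back from $P$ and applying $\Gamma_c(Q,-)$ preserves colimits. So it is the colimit weighted by its values on representable functors, which are the spectra $\Gamma_c(Q_\kappa,\bS)$. Here $\bS$ is the sphere spectrum. There are two cases.
\begin{itemize}
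\item If $\sigma=\emptyset$, then $Q_\kappa$ is an open convex subset of $N_\RR$. It is non-empty by Lemma \ref{lem:fields}(3) and homogeneity. So it maps by an equivalence to $\Gamma_c(N_\RR,\bS)=\bS[-n]$.
\item If $i\in\sigma$, decrease $|z_i|$. This fixes $|y_j|$ for $j\in\tau$ and increases no $|y_j|$. So the fibers of the map on $Q_\kappa$ which forgets $|z_i|$ are half-open intervals, and $\Gamma_c(Q_\kappa,\bS)=0$.
\end{itemize}
The weight is thus zero on $P_+$ and constant with value $\bS[-n]$ on its complement. This is the weight which defines $\C(-)[-n]$. Every map used commutes with the $L_i$ and is natural in the cohomology theory.
\end{proof}

Let ${\rm Fr}_p$ be the map of $\wt X$ which raises all coordinates, and the acting groups, to the $p$-th power in every chart. It preserves the $A_\sigma$, and it acts on $\wt T_\kappa$ by $(u,\alpha)\mapsto(pu,p\alpha)$.

\begin{prop}\label{prop:Fourier}
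There is an equivalence $\Phi:K(\wt T_\bullet)^\vee\to K(T_\bullet)$ of functors on $P$ with $\Phi\epsilon_i\simeq L_i\Phi$. For all but finitely many primes $p$, after inverting $p$,
\begin{equation}\label{eq:Adams}
\psi^p\,\Phi\simeq\Phi\,\psi^p\,{\rm Fr}_{p*}.
\end{equation}
\end{prop}

\begin{proof}
Take the trivial line bundle with coordinates $(u,\alpha,\theta,\zeta)$, where $u\in M_\RR$ and $\zeta\in\CC$. For $\kappa=(\sigma,\tau)\le\kappa'=(\sigma',\tau')$, restrict it to the locus which defines $\wt T_\kappa\times T_{\kappa'}$. Let $w\in M$, $t\in U(1)^{\sigma'}$ and $s\in\RR^\tau$ act by
\begin{align*}
w\cdot(u,\alpha,\theta,\zeta)&=(u+w,\ \alpha,\ \theta,\ \theta^{-w}\zeta),\\
t\cdot(u,\alpha,\theta,\zeta)&=\Bigl(u,\ \alpha,\ v(t)^{-1}\theta,\ \prod_{i\in\sigma'}t_i^{\langle u,v_i\rangle-\alpha_i}\,\zeta\Bigr),\\
s\cdot(u,\alpha,\theta,\zeta)&=\Bigl(u-\sum_{j\in\tau}s_jw_j,\ \alpha,\ \theta,\ \zeta\Bigr).
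\end{align*}
These actions commute, because $\tau\perp\sigma$. An integral $s$ acts as an element of $M$, because $\theta^{w_j}=1$. We obtain Poincar\'e line bundles $\P$ on the stacks $\wt T_\kappa\times T_{\kappa'}$, strictly compatible with the transition maps. They define a class in
\[
K^0\Bigl(\hocolim_{\kappa\le\kappa'}\wt T_\kappa\times T_{\kappa'}\Bigr)=\pi_0\holim_{\kappa\le\kappa'}K(\wt T_\kappa)\otimes_{KU}K(T_{\kappa'}).
\]
This is the group of homotopy classes of natural $KU$-linear maps $K(\wt T_\bullet)^\vee\to K(T_\bullet)$. Let $\Phi$ be the map given by $\P$.

We check that $\Phi$ is an equivalence at $\kappa$. Split $N=N_1\oplus N_2\oplus N_3$, where $N_1$ is the saturation of the span of the $v_i$, $i\in\sigma$, and $N_1\oplus N_2$ is the annihilator of the $w_j$, $j\in\tau$. Accordingly,
\[
\wt T_\kappa\simeq G_1^*\times\wt T_2\times BG_3,\qquad T_\kappa\simeq BG_1\times T_2\times G_3^*.
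\]
Here $G_1$ and $G_3$ are finite abelian groups with character groups $G_1^*$ and $G_3^*$, and $T_2$ and $\wt T_2$ are dual tori. The bundle $\P$ is an exterior product. On a factor $G^*\times BG$, it assigns to a character the corresponding representation, so it matches the two standard bases. On a pair of dual circles it is $1\pm a\otimes b$, where $a$ and $b$ generate the odd $K$-groups. Each factor gives an equivalence, and so does the product by the K\"unneth formula.

The formulas show that $\epsilon_i^*\P=\P\otimes L_i$ and ${\rm Fr}_p^*\P=\P^{\otimes p}$ on the whole diagram. The first identity gives $\Phi\epsilon_i\simeq L_i\Phi$. The map $\psi^p\Phi(\psi^p)^{-1}$ has kernel $\psi^p\P=\P^{\otimes p}$, which is the kernel of $\Phi\,{\rm Fr}_{p*}$. Since $\psi^p$ commutes with ${\rm Fr}_{p*}$, this proves \eqref{eq:Adams}.
\end{proof}

Let $\iota:K_*(\wt X,A)\to K_*(\wt X,V)$ be dual to \eqref{eq:chain}. By \eqref{eq:Bcolim} and Propositions \ref{prop:A} and \ref{prop:Fourier}, $\Phi$ induces an isomorphism $K_{n-*}(\wt X,A)\to K_c^*(X,W)$. These groups are finitely generated because $P$ is finite. The map $\mir:=\Phi\iota^{-1}$ has the properties stated in Theorem \ref{thm:lattice}. \qed

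\section{Proof of Theorem \ref{thm:Galois}}\label{sec:Galois}

Let $\mathcal M$ be the homotopy category of constructible monodromic sheaves of spectra on the \'etale site of $\bA^m_{\overline\QQ}$. For $\F\in\mathcal M$ consider the finite groups
\[
\phi_H(\F)=\pi_0\Gamma(\bA^m,H;\F),\qquad\phi_C(\F)=\pi_0\Gamma(\bA^m,C;\F).
\]
By comparison with the complex topology, $\iota^*:\phi_H\to\phi_C$ and the $\epsilon_i$ are natural isomorphisms on $\mathcal M$. Let $[e]:\Gm^m\to\bA^m$ raise all coordinates to the $e$-th power. Call $[e]_!(\ZZ/b)[m]$, for $e,b\ge1$, a {\em Kummer sheaf}.

\begin{lem}\label{lem:detect}
A natural endomorphism of $\phi_C$ which vanishes on all Kummer sheaves is zero.
\end{lem}

\begin{proof}
For $\sigma\subset[m]$, let $[e]_\sigma:\Gm^\sigma\times\bA^{[m]\setminus\sigma}\to\bA^m$ raise the coordinates in $\sigma$ to the $e$-th power. These \'etale maps form a cube over $\bA^m$. Let $\Q_e$ be the total cofiber of the sheaves $[e]_{\sigma!}\bS$. Then ${\rm Map}(\Q_e,\F)$ is the total fiber of the spectra $\Gamma(\Gm^\sigma\times\bA^{[m]\setminus\sigma},[e]_\sigma^*\F)$. Restriction to the subspaces $\{1\}\times\bA^{[m]\setminus\sigma}=C_\sigma$ gives a natural map
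\[
r:{\rm Map}(\Q_e,\F)\longrightarrow\Gamma(\bA^m,C;\F).
\]

For $\F\in\mathcal M$, this map becomes an equivalence in the colimit over $e$. Indeed, we may contract $\bA^{[m]\setminus\sigma}$ to the origin. It then suffices to note that the cohomology of a finite local system on a torus tends to its stalk along the tower of Kummer covers.

So any $\xi\in\phi_C(\F)$ equals $r(a)$ for some $a:\Q_e\to\F$. The spectrum ${\rm Map}(\Q_e,\F)$ has finitely many non-zero homotopy groups, all finite. Hence $a:\bS\to{\rm Map}(\Q_e,\F)$ factors through a Postnikov truncation $S$ of a Moore spectrum $\bS/b$. Thus $a$ factors through the object $\Q_e\otimes S$ of $\mathcal M$, and $\xi$ lies in the image of $\phi_C(\Q_e\otimes S)$. It is therefore enough to treat these objects.

If $\sigma\ne[m]$, then $[e]_{\sigma!}S$ is constant in some coordinate direction, so $\Gamma(\bA^m,C;[e]_{\sigma!}S)=0$. For $\sigma=[m]$, only the point $C_{[m]}$ contributes. We get
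\[
\Gamma(\bA^m,C;\Q_e\otimes S)\simeq\Gamma(\bA^m,C;[e]_!S[m])\simeq S[\mu_e^m].
\]
Since $S$ is connective with $\pi_0S=\ZZ/b$, there is a projection $\Q_e\otimes S\to[e]_!(\ZZ/b)[m]$, and it is an isomorphism on $\phi_C$. The lemma follows.
\end{proof}

An element $g\in G_\QQ$ gives an automorphism of the scheme $\bA^m_{\overline\QQ}$ which acts as $g$ on points. It preserves $H$, $C$ and $\mathcal M$. So it induces isomorphisms $g^*:\phi_H(\F)\to\phi_H(g^*\F)$, and similarly for $\phi_C$.

\begin{prop}\label{prop:Beta}
For every $\F\in\mathcal M$ we have
\[
\iota^*g^*=g^*\iota^*B_g(\epsilon_1,\dots,\epsilon_m)^*:\phi_H(\F)\longrightarrow\phi_C(g^*\F),
\]
where the $\epsilon_i$ act by the transposes of their actions on homology.
\end{prop}

\begin{proof}
Both sides are natural in $\F$. Their difference, composed with the inverses of $g^*$ and $\iota^*$, is a natural endomorphism of $\phi_C$. By Lemma \ref{lem:detect} we may assume that $\F$ is a Kummer sheaf. The transpose of $\iota^*$ is then a map
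\[
\iota:H_m\Bigl(\bA^m,\partial\cup\bigcup_i\{u_i^e=1\};\ZZ/b\Bigr)\longrightarrow H_m(\bA^m,\partial\cup F_e;\ZZ/b).
\]
The monodromies $\epsilon_i$ are the deck transformations of Section \ref{sec:prelim}, and $g\epsilon_i=\epsilon_i^{\chi(g)}g$ on both groups. We must show that $g\iota=B_g\iota g$.

The source is generated over the group ring by the cube $[0,1]^m$. Its class is Galois invariant, since it is a product of classes determined by their rational end points. The cube and $\Delta$ differ by a chain lying over $O$. So $\iota$ takes the cube to $\Delta$, and the claim is \eqref{eq:Beta}.
\end{proof}

\begin{cor}\label{cor:Beta}
On $K_*(\wt X,A)\otimes\Zh$ we have $g\,\iota=B_g(\epsilon_1,\dots,\epsilon_m)\,\iota\,g$.
\end{cor}

\begin{proof}
Let $\bE$ be finite. The sheaf $\F$ in \eqref{eq:chain} is then the analytification of the \'etale nearby cycles formed with $\KK$. These lie in $\mathcal M$ and are $G_\QQ$-equivariant. The two maps ${\rm sp}$ correspond to the \'etale specialization maps, so they are equivariant.

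The last map in \eqref{eq:chain} is equivariant too. It is the transport, in a finite local system on $\Gm$ over $\QQ$, from the tangential base point to $1$. This path is Galois invariant, because on each Kummer cover it joins the rational points $q^{1/e}$ and $1$.

Now apply Proposition \ref{prop:Beta} to the shifts of $\F$, take for $\bE$ the truncations of $K/b$, and dualize.
\end{proof}

\begin{lem}\label{lem:Frob}
Fix a prime $\ell$. For all but finitely many primes $p$, every arithmetic Frobenius element at $p$ acts on $K_*(\wt X,A)\otimes\ZZ_\ell$ as ${\rm Fr}_{p*}$.
\end{lem}

\begin{proof}
The diagram of the $A_\sigma$ and its endomorphism ${\rm Fr}_p$ are defined over $\ZZ$. Only finitely many groups $G$ contribute to \eqref{eq:end}. Each $A_\sigma^{(G)}$ is covered by toric charts. After inverting finitely many primes, these are vector bundles over products of split tori, finite \'etale schemes and classifying stacks of finite \'etale diagonalizable groups. So their cohomology with finite $\ell$-primary coefficients is locally constant and commutes with base change, away from those primes and $\ell$.

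For all other $p$, and for $\bE$ a truncation of $K/\ell^k$, we may therefore compute $\bE(\wt X,A)$ over $\overline{\mathbb F}_p$. There ${\rm Fr}_p$ is the Frobenius endomorphism of the whole diagram. The absolute Frobenius acts as the identity on \'etale sites, naturally in the stack. Hence ${\rm Fr}_p$ acts on cohomology as the geometric Frobenius element, and on the dual groups as the arithmetic one.
\end{proof}

We can now prove Theorem \ref{thm:Galois}. It suffices to do so after tensoring with $\ZZ_\ell$ for each prime $\ell$. Both sides of the formula are continuous in $g$. By the Chebotarev density theorem, we may assume that $g$ is an arithmetic Frobenius element at a large prime $p$. Then $\psi^{\chi(g)}=\psi^p$.

On the side of $\wt X$, the operation $\psi^p$ commutes with $\iota$ and with the $\epsilon_i$ by naturality. Corollary \ref{cor:Beta}, Lemma \ref{lem:Frob} and Proposition \ref{prop:Fourier} give
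\begin{align*}
\mir\,\psi^pg&=\Phi\,B_g(\epsilon_1,\dots,\epsilon_m)\,\psi^p\,{\rm Fr}_{p*}\,\iota^{-1}\\
&=B_g(L_1,\dots,L_m)\,\Phi\,\psi^p\,{\rm Fr}_{p*}\,\iota^{-1}=\widehat\Gamma_g\,\psi^p\,\mir.
\end{align*}
This proves Theorem \ref{thm:Galois}. \qed

\section{Proof of Theorem \ref{thm:period}}\label{sec:period}

Here $\wt X=\CC^n$, the $y_i$ are the monomials of $\wt f$, and $A=\bigcup_i\{y_i=1\}$. Nothing depends on $q$. So $\iota$ is induced by the inclusions of $V$ and $A$ into $y^{-1}(O)$. Let $e_i$ be the diagonal linear vector fields with $e_iy_k=\delta_{ik}y_k$. The form
\[
\omega={\bf x}^{\bf k}d{\bf x}=|G_f|^{-1}\,y_1^{c_1}\cdots y_n^{c_n}\,d\log y_1\wedge\dots\wedge d\log y_n
\]
has weight $c_i$ for $e_i$.

Represent the Chern character of $\iota^{-1}\gamma$ by a rational chain with iterated boundaries $\gamma_\sigma\subset A_\sigma$. For each $\sigma$, attach the chain swept out from $\gamma_\sigma$ by the forward flows of the $e_i$, $i\in\sigma$. The result is a rapid decay cycle $\gamma^\infty$. It represents $\gamma$, since the attached chains lie in $y^{-1}(O)$. The same construction completes each $\gamma_\sigma$ to a cycle $\gamma_\sigma^\infty$ in $A_\sigma$.

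For $i\in\rho$, the entire function
\[
\varphi_i(y)=\sum_{r\ge0}\frac{(-y)^r}{r!\,(r+c_i)}
\]
satisfies $(y\partial_y+c_i)\varphi_i=e^{-y}$, and $y^{c_i}\varphi_i(y)\to\Gamma(c_i)$ as $y\to+\infty$. By Cartan's formula,
\[
e^{-\wt f}\omega=d\Bigl(\varphi_i(y_i)\,e^{-\sum_{k\ne i}y_k}\,e_i\lrcorner\,\omega\Bigr).
\]
Cut $\gamma^\infty$ at a large time of the flow of $e_i$, apply Stokes' theorem, and let that time tend to infinity. This gives
\[
\int_{\gamma^\infty}e^{-\wt f}\omega=\Gamma(c_i)\int_{\gamma_{\{i\}}^\infty}e^{-\sum_{k\ne i}y_k}\,e_i\lrcorner\,\omega.
\]
Repeating this for all $i\in\rho$, with product orientations, we obtain
\begin{equation}\label{eq:reduced}
\int_{\gamma^\infty}e^{-\wt f}\omega=\frac{1}{|G_f|}\prod_{i\in\rho}\Gamma(c_i)\int_{\gamma_\rho^\infty}e^{-\sum_{k\notin\rho}y_k}\,{\bf x}^{{\bf k}+{\bf 1}}\bigwedge_{k\notin\rho}d\log y_k.
\end{equation}

It remains to identify $\gamma_\rho$. No $w_j$ is orthogonal to all the $v_i$, $i\in\rho$. So $A_\rho$ lies in the open torus and is a finite covering of $(\CC^*)^{[n]\setminus\rho}$. Its deck group $A_{[n]}$ is generated by the $\epsilon_i$, and $\epsilon_i\mapsto L_i$ identifies it with the character group of $G_f$. The homology of $A_\rho$ relative to $\bigcup_{k\notin\rho}\{y_k=1\}$ is concentrated in one degree, and it is free of rank one over the group ring. A generator $\gamma_0$ is the lift, ending at the identity, of the cube
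\[
y_k=\ee[\alpha_k],\qquad-1\le\alpha_k\le0,\qquad k\notin\rho.
\]

Restrict a functor on $P$ to the subset $\{\sigma\supset\rho\}$ and extend it by zero. Under \eqref{eq:Bcolim} this gives the iterated boundary map $\iota^{-1}\gamma\mapsto\gamma_\rho$. Under Proposition \ref{prop:A} it gives the restriction to $Z$. So $\Phi$ takes $\gamma_\rho$ to $(\mir\,\gamma)|_Z$. We orient $N_\RR$ so that, for $\rho=[n]$, the identity point goes to the trivial representation.

We claim that $\Phi(\gamma_0)=[\O_0]$. The cube lifts to $M_\RR$, and over $M_\RR$ the bundle $\P$ is equivariant for translations of $\theta$. So $\Phi(\gamma_0)$ lifts to $K^0_{c,U(1)^n}(Z)$. On this group the restriction to the origin is injective. That restriction is the image of the alternating sum of the vertices of the cube, namely $\prod_{k\notin\rho}(1-L_k^{-1})$. This is also the restriction of $[\O_0]$, which proves the claim.

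Hence $\gamma_\rho={\rm ind}_Z(\mir\,\gamma)\cdot\gamma_0$, where $L_i$ acts as $\epsilon_i$. The transformation $\epsilon_i$ multiplies the integrand of \eqref{eq:reduced} by $\ee[c_i]$. Finally, the completion of $\gamma_0$ is a product of Hankel contours, and for $c_k\in\ZZ_{\le0}$ we have
\[
\oint e^{-y}y^{c_k}\frac{dy}y=\frac{2\pi\sqrt{-1}\,(-1)^{c_k}}{(-c_k)!}.
\]
Substituting in \eqref{eq:reduced} proves Theorem \ref{thm:period}. \qed

\end{document}
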